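# Supercritical sharpness and slab percolation for the random-cluster model with any q ≥ 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the random-cluster model with any real $q\ge1$ is sharp on the supercritical side, on $\mathbb Z^d$, on slabs, and on all periodic graphs with cubic symmetry in dimension $d\ge2$. For every $p>p_c$, large clusters are locally unique uniformly in the boundary condition, and finite clusters have exponentially decaying radius. For $d\ge3$ the slab threshold of $\mathbb Z^d$ equals $p_c$. This extends the theorems of Grimmett–Marstrand ($q=1$) and Bodineau ($q=2$) to all $q\ge1$, and answers a question of Pisztora.

## 1. Introduction

### 1.1 Previous results

Manolescu and Raoufi [MR] proved that the random-cluster model with $q\ge1$ on a slab $\mathcal G\times S$ has exponential decay below $p_c$ and an infinite cluster above $p_c$. Duminil-Copin, Raoufi and Tassion [DRT] then proved this on transitive graphs, including $\mathbb Z^d$. These results do not control finite clusters, or the effect of boundary conditions, above $p_c$.

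Such control, called supercritical sharpness, is known in the following cases.

- For $q=1$: on $\mathbb Z^d$ [GM], on transitive graphs of polynomial growth [CMT], and on all transitive graphs [DERST].
- For $q=2$ on $\mathbb Z^d$ [B, S]. This was recently extended to the cluster representations of even real-valued spin models [GKPPS]. These proofs use an inequality of Lebowitz for models with $\pm$ symmetry.
- On planar graphs, by duality, and in perturbative regimes.

For general $q$, Pisztora's coarse graining [P] applies above a *slab threshold*, and he asked whether this threshold equals $p_c$; see also [G, §5.7] and the questions in [DT]. Duminil-Copin and Tassion [DT] proved that the critical points of $\mathbb Z^r\times(\mathbb Z/2n\mathbb Z)^{d-r}$ converge to that of $\mathbb Z^d$ for integer $q\ge 2$ and $r\ge3$. To our knowledge, Pisztora's question was open even for the three-state Potts model on $\mathbb Z^3$.

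### 1.2 Setting

Fix $q\ge1$ and $d\ge2$. Let $\Gamma$ be the group generated by the translations, coordinate permutations and sign changes of $\mathbb Z^d$. Let $\mathbb G$ be a connected, locally finite graph on which $\Gamma$ acts by automorphisms, with the translations acting freely and with finitely many orbits. Examples are $\mathbb Z^d$, the products $\mathbb Z^d\times S$ with $S$ finite and connected, and the square-symmetric slabs $\mathcal G\times S$ for which the proof in [MR] is written.

Write $\|\cdot\|$ for the sup norm, and call points of $\mathbb Z^d$ *sites*. We cover the vertices and edges of $\mathbb G$ by finite connected subgraphs $H_x$, $x\in\mathbb Z^d$, called *cells*, such that:

- $H_x$ meets $H_y$ if $x,y$ are nearest neighbours, and is disjoint from $H_y$ if $\|x-y\|\ge2$;
- for each $\gamma\in\Gamma$, some automorphism maps $H_x$ to $H_{\gamma x}$ for all $x$.

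For $\mathbb G=\mathbb Z^d$ take $H_x=2x+[-1,1]^d$. In general, take a finite connected subgraph $H$, invariant under the stabiliser of the origin, which meets $H+e_1$ and whose translates cover $\mathbb G$. Then set $H_x=\bigcup_{\|z\|\le k}(H+(2k+1)x+z)$ with $k$ large.

**A set $B$ of sites also denotes the subgraph $\bigcup_{x\in B}H_x$.** Let $\Lambda_n(x)=\{y:\|y-x\|\le n\}$ and $\partial\Lambda_n(x)=\{y:\|y-x\|=n\}$, omitting $x$ when $x=0$. Successive cells along a path are at distance at most one, so a path cannot jump over $\partial\Lambda_n$. Fix a vertex $o\in H_0$.

For a finite graph $G$ and a partition $\xi$ of its vertices, the random-cluster measure is
$$\phi^\xi_{G,p}(\omega)\propto\Big(\frac p{1-p}\Big)^{|\omega|}q^{k^\xi(\omega)}.$$
Here $|\omega|$ counts open edges, and $k^\xi$ counts clusters after each class of $\xi$ is identified to a point. We write $\leftrightarrow$ for connection by an open path, and $\leftrightarrow_\xi$ if jumps within classes of $\xi$ are allowed. The cluster of $o$ is $C_o$.

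A *boundary condition* on $\Lambda_n$ is a partition that identifies only vertices of $\partial\Lambda_n$. The free and wired conditions are denoted by $0$ and $1$. Infinite-volume measures are weak limits of such measures. The wired limit is $\phi_p^1$, and $p_c=\inf\{p:\phi^1_p(o\leftrightarrow\infty)>0\}$.

Let $\mathrm{Arm}(m,\ell)$ be the event that the configuration in $\Lambda_\ell$ has two distinct clusters meeting both $\Lambda_m$ and $\partial\Lambda_\ell$. The local uniqueness event is
$$U_n=\{\Lambda_n\leftrightarrow\partial\Lambda_{6n}\}\setminus\mathrm{Arm}(2n,4n).$$

### 1.3 New results

**Theorem 1.** *Let $q\ge1$ and $p_c<p<1$. There are $c,C>0$ such that the following hold.*

*(a) $\phi^0_{\Lambda_n,p}(u\leftrightarrow v)\ge c$ for all $n$ and all vertices $u,v$ of $\Lambda_n$.*

*(b) $\min_\xi\phi^\xi_{\Lambda_{6n},p}(U_n)\to1$ as $n\to\infty$, where the minimum is over all boundary conditions.*

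*(c) For every infinite-volume measure $\phi$ with parameters $p,q$, and all $n$,*
$$\phi(o\leftrightarrow\partial\Lambda_n,\ |C_o|<\infty)\le Ce^{-cn},\qquad \phi(n\le|C_o|<\infty)\le Ce^{-cn^{(d-1)/d}}.$$

**Theorem 2.** *Let $q\ge1$, $2\le r<d$ and $p>p_c(\mathbb Z^d,q)$. There is $L$ such that the subgraphs $S_{L,n}=[-n,n]^r\times[-L,L]^{d-r}$ of $\mathbb Z^d$ satisfy*
$$\inf_n\ \min_{u,v\in S_{L,n}}\phi^0_{S_{L,n},p}(u\leftrightarrow v)>0.$$
*In particular, $p_c(\mathbb Z^r\times[-L,L]^{d-r},q)\to p_c(\mathbb Z^d,q)$ as $L\to\infty$.*

On the slabs above, Theorem 1(c) upgrades the theorem of [MR] to exponential decay of finite connections at every $p\ne p_c$. By the Edwards–Sokal coupling, Theorem 2 says that for every Potts model on $\mathbb Z^d$, $d\ge3$, the slab threshold is the critical temperature. We do not prove that the free and wired measures agree at every $p>p_c$.

### 1.4 Method

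The difficulty is that exploring a cluster creates a free boundary, whose influence is not known to decay quickly. We avoid this by gluing connections with the Kozma–Nitzan inequality [KN], recently proved for $q\ge1$ by Jiang, Lang and Sun [JLS]. Two new estimates make it applicable.

- A min-cut argument compares a volume gain with a surface cost. It shows that a free box of size $N$ has arms of length $N/\log^5N$ (Section 3).
- Identifying two vertices helps a connection no more than a controlled increase of $p$ does (Section 4). This lets us plant sparse "wired seeds" at negligible cost.

Seeds and steering come from [GM, KN], and an independent layer of seeds appears in [DERST]. The comparison of derivatives is in the spirit of [AG]. Combining two-arm bounds with a sharp-threshold theorem follows [DKT, CMT].

## 2. Tools

From now on we use the parameter $t=\log\frac p{1-p}$, with critical value $t_c$. Then $\frac d{dt}\phi_t(f)=\mathrm{Cov}(f,|\omega|)$ in finite volume. We write $|\omega_Q|$ for the number of open edges in $Q$. Constants, and the meaning of "large", may depend on $\mathbb G$, $q$ and fixed values of $t$.

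We use freely the FKG inequality, the domain Markov property, finite energy, and monotonicity in $t$, in $\xi$ and in the domain [G]. Random-cluster measures with $q\ge1$ are monotonic, and so are their marginals. We also use three quoted results.

**(T1)** [DRT, Theorem 1.1]. Let $\mu$ be monotonic and $A$ increasing. If a decision tree determining $A$ reveals the edge $e$ with probability $\delta_e$, then
$$\mu(A)(1-\mu(A))\le\sum_e\delta_e\,\mathrm{Cov}(1_A,\omega_e).$$

**(T2)** [GG, Theorem 5.1]. Let $\mu$ be positive and monotonic, with edge marginals in $[a,1-a]$. Let $A$ be a nontrivial increasing event and $\delta=\max_e\mathrm{Cov}(1_A,\omega_e)$. Then, with $c=c(a)>0$,
$$\mathrm{Cov}(1_A,|\omega|)\ge c\,\mu(A)(1-\mu(A))\log(c/\delta).$$

**(T3)** [JLS, Corollary 1]. Let $\phi$ be a random-cluster measure on a finite graph, with $q\ge1$ and arbitrary edge parameters in $[0,1]$. For a vertex $o$ and vertex sets $R\neq\emptyset$ and $T$,
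$$\phi(o\leftrightarrow T)\ge\phi(o\leftrightarrow R)\min_{a\in R}\phi(a\leftrightarrow T).$$
Since edges of parameter $1$ are allowed, this applies to $\phi^\xi$ and $\leftrightarrow_\xi$.

Suppose $f$ is increasing and changes by at most $1$ when an edge is flipped. Then $|\omega|-f$ is increasing. For increasing $g$ and $\lambda>0$, it follows that
$$\mathrm{Cov}(g,f)\le\mathrm{Cov}(g,|\omega|),\tag{1}$$
$$\phi_t(e^{\lambda f})\le e^{\lambda\phi_{t+\lambda}(f)}.\tag{2}$$
Indeed, (1) is FKG. For (2), a variant of an inequality of Grimmett and Piza [GP], FKG and Jensen's inequality give
$$\phi_t(e^{\lambda f})=\frac{\phi_{t+\lambda}(e^{-\lambda(|\omega|-f)})}{\phi_{t+\lambda}(e^{-\lambda|\omega|})}\le\frac1{\phi_{t+\lambda}(e^{-\lambda f})}\le e^{\lambda\phi_{t+\lambda}(f)}.$$

## 3. Arms in free boxes

**Proposition 3.** *Let $t>t_c$. For large $N$ and all $n\le N/\log^5N$,*
$$\phi^0_{\Lambda_N,t}(0\leftrightarrow\partial\Lambda_n)\ge(\log N)^{-2}.$$

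*Proof.* Write $t=s+2\lambda$ with $s>t_c$ and $\lambda>0$. Put $r=\lfloor N/\log^2N\rfloor$ and $M=\lfloor N/4\rfloor$.

*Step 1: a polynomial bound.* Let $Y_x$ be the maximal number of edge-disjoint open paths from $\Lambda_r(x)$ to $\partial\Lambda_{2r}(x)$. By Menger's theorem, it is also the least number of edges that must be closed to disconnect these sets. Let $Z$ be the same quantity for $\Lambda_M$ and $\partial\Lambda_{2M}$. Set
$$y=\phi^1_s(Y_0)\ge\phi^1_s(o\leftrightarrow\infty)>0.$$

Cover $\partial\Lambda_M$ by $O(\log^{2d-2}N)$ boxes $\Lambda_r(x)$ centred on it. The union of the corresponding cuts disconnects $\Lambda_M$ from $\partial\Lambda_{2M}$. Hence, by translation invariance,
$$\phi_s^1(Z)\le Cy\log^{2d-2}N.$$

Choose a set $\mathcal X$ of at least $c\log^{2d}N$ sites such that the subgraphs $\Lambda_{2r}(x)$, $x\in\mathcal X$, are disjoint and lie in $\Lambda_M$. The function $f=\sum_{x\in\mathcal X}Y_x$ satisfies the hypothesis of (2).

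Map a configuration $\omega$ on $\Lambda_{2M}$ to $\omega'\in\{Z=0\}$ by closing a minimum cut. If $Z(\omega)=k$, then $f(\omega)\le f(\omega')+k$ and $\phi^1_s(\omega)\le C^k\phi_s^1(\omega')$. Each $\omega'$ has at most $(CN^d)^k$ preimages with $Z=k$. Therefore
$$\phi^1_s\big(e^{\lambda f}N^{-(d+1)Z}\big)\le\sum_{k\ge0}(C/N)^k\,\phi^1_s\big(e^{\lambda f}1_{Z=0}\big)\le2\phi^0_{\Lambda_{2M},s}(e^{\lambda f}).$$
For the last inequality, condition on the clusters meeting $\partial\Lambda_{2M}$. On $\{Z=0\}$, the remaining graph contains $\Lambda_M$ and carries the free measure.

Apply Jensen's inequality on the left and (2) on the right:
$$\lambda|\mathcal X|y-Cy\log^{2d-1}N\le\log2+\lambda\phi^0_{\Lambda_{2M},s+\lambda}(f).$$
So $\phi^0_{\Lambda_{2M},s+\lambda}(Y_x)\ge y/2$ for some $x\in\mathcal X$. Moreover,
$$Y_x\le C\,\#\{z\in\Lambda_r(x):z\leftrightarrow\partial\Lambda_r(z)\}.$$
Thus some $z\in\Lambda_M$ is connected to $\partial\Lambda_r(z)$ with probability at least $cr^{-d}$. Since $\Lambda_{2M}\subset\Lambda_{3M}(z)$,
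$$\phi^0_{\Lambda_{3M},s+\lambda}(0\leftrightarrow\partial\Lambda_r)\ge N^{-d}.\tag{3}$$

*Step 2: amplification.* Let $a(j)=\phi^0_{\Lambda_N,t}(0\leftrightarrow\partial\Lambda_j)$. Suppose that $a(n)<(\log N)^{-2}$ for some $n\le N/\log^5N$. Consider $A=\{0\leftrightarrow\partial\Lambda_r\}$ under $\phi^0_{\Lambda_{3M},s'}$, for $s'\le t$.

For each $1\le k\le r$, the event $A$ is determined by exploring the clusters of $\partial\Lambda_k$ inside $\Lambda_r$. An edge of $H_z$, $z\in\Lambda_r$, is revealed only if $z\leftrightarrow\partial\Lambda_k$. This has probability at most $a(|\|z\|-k|)$, because $\Lambda_{3M}\subset\Lambda_N(z)$. The average over $k$ is at most
$$\frac2r\sum_{j=0}^ra(j)\le3(\log N)^{-2}.$$

By (T1), averaged over $k$, the log-odds of $A$ increase by at least $\frac\lambda3\log^2N$ between $s+\lambda$ and $t$. With (3), this gives $a(n)\ge a(r)\ge1/2$, a contradiction. ∎

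Define $\tau_t(m)=\min_{u,v}\phi^0_{\Lambda_m,t}(u\leftrightarrow v)$, the minimum being over all vertices of $\Lambda_m$.

**Corollary 4.** *For $t>t_c$ and large $m$, we have $\tau_t(m)\ge\exp(-\log^9m)$.*

*Proof.* Let $D$ be at least a large constant $D_0$, and let $1\le n\le D/\log^6D$. By Proposition 3, a union bound and symmetry, some site $z\in\Lambda_n$ with $z_1=n$ satisfies
$$\phi^0_{\Lambda_{\lfloor D/2\rfloor},t}(0\leftrightarrow z)\ge D^{-(d-1)}.$$
Reflect this event in the hyperplane $\{x_1=n\}$, and open the cells $H_z$ and $H_{2ne_1}$. By FKG,
$$\phi^0_{\Lambda_D,t}(0\leftrightarrow2ne_1,\ H_{2ne_1}\text{ is fully open})\ge D^{-2d}.\tag{4}$$
The same holds in every coordinate direction.

Call $m-\|x\|$ the depth of a site $x$. By opening boundedly many cells, we can join any vertex of $\Lambda_m$ to a fully open cell whose site has even coordinates and depth at least $D_0$.

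Now move towards $0$ in rounds. In a round starting at depth $D$, move each coordinate $x_i$ in turn towards $0$ by $\min\{2\lfloor D/\log^6D\rfloor,|x_i|\}$. The depth never decreases, so (4) applies to each move. A round either ends at $0$ or increases the depth by $2\lfloor D/\log^6D\rfloor$. Hence there are $O(\log^7m)$ moves, each of probability at least $m^{-2d}$. FKG gives $\tau_t(m)\ge\exp(-C\log^8m)$. ∎

## 4. The price of a wire

Adding a *wire* between two vertices means merging their classes in the partition.

**Lemma 5.** *Let $Q$ be a finite connected graph, and let $\tau=\min_{u,v}\phi^0_{Q,t}(u\leftrightarrow v)$. Fix vertices $a,b$ of $Q$. For a partition $\xi$ of its vertices, put*
$$\nu(\xi)=\phi^\xi_{Q,t}(|\omega|),\qquad g(\xi)=\phi^\xi_{Q,t}(a\leftrightarrow_\xi b).$$
*If $\xi'$ is coarser than $\xi$, then*
$$(q-1)\big(g(\xi')-g(\xi)\big)\le\frac q\tau\big(\nu(\xi')-\nu(\xi)\big).$$

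*Proof.* By telescoping, we may assume that $\xi'$ is $\xi$ with one wire $uv$ added. Let $B=\{u\leftrightarrow_\xi v\}$ and $\beta=\phi^\xi(B)\ge\tau$. Then
$$\frac{d\phi^{\xi'}}{d\phi^\xi}=\frac{1+(q-1)1_B}{1+(q-1)\beta}.\tag{5}$$
By (1), $\mathrm{Cov}(1_B,|\omega|)\ge\beta(1-\beta)$. Hence
$$\nu(\xi')-\nu(\xi)\ge\frac{q-1}q\,\tau(1-\beta).$$

Conditionally on $B$, the two measures agree, and so do the relations $\leftrightarrow_\xi$ and $\leftrightarrow_{\xi'}$. Both measures give $B$ mass at least $\beta$. Thus $g(\xi')-g(\xi)\le1-\beta$. ∎

### 4.1 Mixing and two arms

Define
$$\Delta_t(m,\ell)=\phi^1_{\Lambda_\ell,t}(|\omega_{\Lambda_m}|)-\phi^0_{\Lambda_\ell,t}(|\omega_{\Lambda_m}|).$$
This bounds $\phi^1_{\Lambda_\ell,t}(A)-\phi^0_{\Lambda_\ell,t}(A)$ for every increasing event $A$ depending on $\Lambda_m$, because $|\omega_{\Lambda_m}|-1_A$ is increasing. Define also
$$\ell(m)=\lceil\exp(\log^{10}m)\rceil,\qquad\alpha_t(m)=\max_\xi\phi^\xi_{\Lambda_{\ell(m)},t}\big(\mathrm{Arm}(m,\ell(m))\big),$$
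where the maximum is over boundary conditions.

**Lemma 6.** *For $1\le m\le\ell/4$, with $C$ independent of $q$,*
$$\int_{\mathbb R}\Delta_t(m,\ell)\,dt\le C(\log q)\,m^d/\ell.\tag{6}$$
*For $t_0>t_c$ and large $m$,*
$$\int_{t_0}^\infty\alpha_t(m)\,dt\le1/m.\tag{7}$$

*Proof.* Let $L=\lfloor\ell/2\rfloor$. Pack $\Lambda_L$ with at least $c(\ell/m)^d$ disjoint boxes $\Lambda_m(x)$. Each centre satisfies $\Lambda_L\subset\Lambda_\ell(x)$. By monotonicity,
$$c(\ell/m)^d\Delta_t(m,\ell)\le\phi^1_{\Lambda_L,t}(|\omega|)-\phi^0_{\Lambda_L,t}(|\omega|)=\frac d{dt}\log\frac{\mathcal Z^1}{\mathcal Z^0},$$
where $\mathcal Z^1,\mathcal Z^0$ are the partition functions on $\Lambda_L$. Their ratio lies in $[q^{-CL^{d-1}},1]$. Integrating gives (6).

Now let $\ell=\ell(m)$ and $q>1$. On $\mathrm{Arm}(m,\ell)$, there are vertices $a,b$ of $\Lambda_m$ with $a\leftrightarrow_1b$ but $a\not\leftrightarrow b$. For given $a,b$ and any boundary condition, this has probability at most
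$$\phi^1_{\Lambda_\ell,t}(a\leftrightarrow_1b)-\phi^0_{\Lambda_\ell,t}(a\leftrightarrow b).$$
Couple the two measures monotonically outside $\Lambda_m$, and apply Lemma 5 to the ordered partitions induced on $\Lambda_m$. The difference is then at most $q\Delta_t(m,\ell)/((q-1)\tau_t(m))$.

Sum over $a,b$, and use (6) and $\log q\le q-1$:
$$\int_{\mathbb R}\tau_t(m)\alpha_t(m)\,dt\le Cq\,m^{3d}/\ell.$$
The integrand is continuous in $q$, so Fatou's lemma extends this bound to $q=1$. Finally, $\tau_t(m)\ge\tau_{t_0}(m)\ge\exp(-\log^9m)$ for $t\ge t_0$, which gives (7). ∎

### 4.2 Gluing

**Lemma 7.** *Let $G$ be a finite graph, $\zeta$ a partition of its vertices, and $Q$ a connected subgraph, with $\tau$ as in Lemma 5. Let $\zeta'$ be $\zeta$ with a wire added between $a,b\in Q$. For a vertex $o$ and a vertex set $T$, let $A=\{o\leftrightarrow_\zeta T\}$ and $A'=\{o\leftrightarrow_{\zeta'}T\}$. Then*
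$$\phi^{\zeta'}_{G,t}(A')-\phi^\zeta_{G,t}(A)\le\frac{2q}\tau\,\mathrm{Cov}(1_A,|\omega_Q|),$$
*where the covariance is under $\phi=\phi^\zeta_{G,t}$.*

*Proof.* Let $B=\{a\leftrightarrow_\zeta b\}$. By the density formula (5), the left side is at most
$$(q-1)\mathrm{Cov}(1_A,1_B)+q\,\phi(A'\setminus A).\tag{8}$$
Let $\eta$ be the configuration off the edges of $Q$. Let $\xi$ be the partition of $Q$ induced by $\eta$ and $\zeta$. Then $\mathrm{Cov}(1_A,|\omega_Q|)=V_1+V_2$, where
$$V_1=\phi\big(\mathrm{Cov}(1_A,|\omega_Q|\mid\eta)\big)\ge0,\qquad V_2=\mathrm{Cov}\big(\phi(A\mid\eta),\nu(\xi)\big)\ge0.$$

Decompose $\mathrm{Cov}(1_A,1_B)$ in the same way. Its first part is at most $V_1$, by (1). Its second part is $\mathrm{Cov}(\phi(A\mid\eta),g(\xi))$. By Lemma 5, the function $\frac q\tau\nu(\xi)-(q-1)g(\xi)$ is increasing in $\eta$. So is $\phi(A\mid\eta)$. By FKG, the first term of (8) is therefore at most
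$$(q-1)V_1+\frac q\tau V_2\le\frac q\tau(V_1+V_2).$$

For the second term, suppose that $A'\setminus A$ is possible given $\eta$. Then $o$ and $T$ are each joined to a vertex of $Q$ using only $\eta$ and $\zeta$. Hence $\phi(A\mid\eta)\ge\tau$, and by (1),
$$\phi(A'\setminus A\mid\eta)\le1-\phi(A\mid\eta)\le\tau^{-1}\mathrm{Var}(1_A\mid\eta)\le\tau^{-1}\mathrm{Cov}(1_A,|\omega_Q|\mid\eta).$$
So the second term of (8) is at most $qV_1/\tau$. ∎

**Proposition 8 (gluing).** *Let $G\ni0$, $W\neq\emptyset$ and $X$ be finite sets of sites, and let $M\ge1$. Suppose that $0\in X\subset\Lambda_M$ and that $\Lambda_M(x)\subset G$ for all $x\in W$. Let $k$ be the number of vertices of the subgraph $X$. Let $E_h$ be the event that $C_o$ meets $H_x$ for at least $h$ sites $x\in W$.*

*For $\varepsilon\in(0,1)$, put $\rho=c\varepsilon\tau_t(M)/(kM^d)$, with $c=c(\mathbb G,q)>0$ small enough. Then, for every $T\subset G$,*
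$$\phi^0_{G,t+\varepsilon}(o\leftrightarrow T)\ge(1-e^{-h\rho^k})\,\phi^0_{G,t}(E_h)\,\min_{x\in W}\phi^0_{G,t}(x+X\leftrightarrow T).$$

*Proof.* For each $x\in W$, choose a root vertex $a_x\in H_x$. Consider $k$ potential wires, one from $a_x$ to each vertex of $x+X$. Include all these wires independently with probability $\sigma\le1/2$, and let $\zeta$ be the resulting partition. Set
$$\Psi(\sigma,s)=\mathbb E\big[\phi^\zeta_{G,s}(o\leftrightarrow_\zeta T)\big].$$

The derivative $\partial_\sigma\Psi$ is $(1-\sigma)^{-1}$ times the sum, over potential wires, of the expected gain from adding that wire to $\zeta$. For a wire belonging to $x$, bound the gain by Lemma 7 with $Q=\Lambda_M(x)$. Each edge lies in $O(M^d)$ of these boxes, and every edge has nonnegative covariance with the connection event. Thus, for $s\ge t$,
$$\partial_\sigma\Psi\le K\,\partial_s\Psi,\qquad K=CkM^d/\tau_t(M).$$
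Choose $c$ so that $K\rho\le\varepsilon$ and $\rho\le1/2$. Then $\sigma\mapsto\Psi(\sigma,t+K(\rho-\sigma))$ is nonincreasing on $[0,\rho]$. Hence
$$\Psi(\rho,t)\le\Psi(0,t+\varepsilon)=\phi^0_{G,t+\varepsilon}(o\leftrightarrow T).$$

Now take $\sigma=\rho$. Let $W'$ be the set of $x\in W$ whose $k$ wires are all present. Apply (T3) to $\phi^\zeta_{G,t}$ with $R=\{a_x:x\in W'\}$. Since $\phi^\zeta_{G,t}$ dominates $\phi^0_{G,t}$,
$$\phi^\zeta_{G,t}(o\leftrightarrow_\zeta T)\ge\phi^0_{G,t}(o\leftrightarrow W')\min_{x\in W}\phi^0_{G,t}(x+X\leftrightarrow T).$$
This is also true if $W'$ is empty. Sites belong to $W'$ independently with probability $\rho^k$. So the average of $\phi^0_{G,t}(o\leftrightarrow W')$ is at least $(1-e^{-h\rho^k})\phi^0_{G,t}(E_h)$. ∎

## 5. Small seeds

For large $n$, write $n^+=\lceil n\log^6n\rceil$ and $\kappa=\log\log n$. Note that $\exp(\kappa^C)=n^{o(1)}$ for every fixed $C$. For fixed $t>t_c$ and large $n$, Proposition 3 gives
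$$\phi^0_{\Lambda_{n^+},t}(0\leftrightarrow\partial\Lambda_{2n})\ge(\log n)^{-3}.\tag{9}$$
A *facet* of $\Lambda_n$ is an image of $\{n\}\times[0,n]^{d-1}$ under coordinate permutations and sign changes.

**Proposition 9.** *Let $t>t_c$. For large $n$, there are $M\le\exp(\kappa^C)$ and a set $0\in X\subset\Lambda_M$ of at most $\kappa^C$ sites such that, for every facet $F$ of $\Lambda_n$,*
$$\phi^0_{\Lambda_{2n^+},t}(X\leftrightarrow F)\ge1-e^{-c\kappa^2}.$$

*Proof.* Fix $t_c<t_0<t_1<t$. Put $\mu_s=\phi^0_{\Lambda_{n^+},s}$, $m=\lceil e^{\kappa^2}\rceil$ and $\ell=\ell(m)$.

*Step 1: a box as seed.* For $0\le j\le m$, let
$$A_j=\{\Lambda_{3j\ell}\leftrightarrow\partial\Lambda_{2n-3j\ell}\}.$$
These events increase with $j$. So there is $j<m$ with
$$\int_{t_0}^{t_1}\mu_s(A_{j+1}\setminus A_j)\,ds\le C/m.\tag{10}$$
Write $A=A_j=\{S\leftrightarrow T\}$, where $S=\Lambda_{3j\ell}$ and $T=\{x\in\Lambda_{n^+}:\|x\|\ge2n-3j\ell\}$.

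Let $e$ be an edge of $H_z$, with $z\in\Lambda_{2n}$, and let $Q=\Lambda_m(z)$. Let $A^Q\supset A$ be the event that $A$ holds once all edges of $Q$ are opened. It depends only on edges outside $Q$, so $\mathrm{Cov}(1_{A^Q},\omega_e)\le\Delta_s(1,m)$.

On $A^Q\setminus A$, both $S$ and $T$ are connected to $Q$, but not to each other. There are two cases.

- If the set of sites $\Lambda_\ell(z)$ avoids $S$ and $T$, then $\mathrm{Arm}(m,\ell)$ occurs around $z$.
- Otherwise, either $Q\subset\Lambda_{3(j+1)\ell}$, or all sites of $Q$ have norm at least $2n-3(j+1)\ell$. Then $A_{j+1}$ occurs.

Consequently,
$$\max_{e\in\Lambda_{2n}}\mathrm{Cov}(1_A,\omega_e)\le\Delta_s(1,m)+\alpha_s(m)+\mu_s(A_{j+1}\setminus A_j).$$
By (6), (7) and (10), the right side has integral at most $C/m$ over $[t_0,t_1]$. It is therefore at most $m^{-1/2}$ on at least half of that interval.

Apply (T2) to the marginal of $\mu_s$ on $\Lambda_{2n}$, and use $\frac d{ds}\mu_s(A)\ge\mathrm{Cov}(1_A,|\omega_{\Lambda_{2n}}|)$. The log-odds of $A$ increase by at least $c\kappa^2$ between $t_0$ and $t_1$. By (9), they are at least $-3\kappa$ at $t_0$. Setting $m_1=3m\ell$ and using $A\subset A_m$, we obtain
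$$\mu_s(\Lambda_{m_1}\leftrightarrow\partial\Lambda_{2n-m_1})\ge1-e^{-c\kappa^2}\qquad(s\ge t_1).\tag{11}$$

*Step 2: a few sites as seed.* Let $\ell_1=\ell(m_1)$ and $J=\lceil\kappa^2\log^3\ell_1\rceil$. Let $x_i=3i\ell_1^+e_1$ for $0\le i<J$, and $M=3J\ell_1^+$. Since $\log\ell_1=O(\kappa^{200})$, we have $J\le\kappa^C$ and $M\le\exp(\kappa^C)$.

By (7), we can choose $s\in[t_1,t]$ with $\alpha_s(m_1)\le Ce^{-\kappa^2}$. Under $\phi^0_{\Lambda_{2n^+},s}$, consider the following events.

1. For some $i$, $x_i\leftrightarrow\partial\Lambda_{\ell_1}(x_i)$. The boxes $\Lambda_{\ell_1^+}(x_i)$ are disjoint. By (9) and successive conditioning, this fails with probability at most $(1-(\log\ell_1)^{-3})^J\le e^{-\kappa^2}$.
2. Around every $x_i$, the event in (11) occurs and $\mathrm{Arm}(m_1,\ell_1)$ does not. This fails with probability at most $J(e^{-c\kappa^2}+Ce^{-\kappa^2})$.

When both hold, some $x_i$ is connected to $\partial\Lambda_{2n-m_1}(x_i)$, and hence to $\partial\Lambda_n$.

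Let $X$ consist of all images of the $x_i$ under coordinate permutations and sign changes. Then $\phi^0_{\Lambda_{2n^+},t}(X\not\leftrightarrow\partial\Lambda_n)\le e^{-c\kappa^2}$. The $d2^d$ facets cover $\partial\Lambda_n$. By symmetry and FKG,
$$\phi^0_{\Lambda_{2n^+},t}(X\not\leftrightarrow F)^{d2^d}\le e^{-c\kappa^2}.\qquad∎$$

## 6. Long-range order with free boundary conditions

Put $\varepsilon_n=(\log n)^{-20}$. The next lemma shrinks a target box at a very small cost.

**Lemma 10.** *Let $t_0>t_c$. There is $c_0\in(0,1)$ such that the following holds for large $n$. For all $t\ge t_0$, all sites $y$, and all finite $G\supset\Lambda_{3n^+}(y)\cup\{0\}$,*
$$\phi^0_{G,t+d\varepsilon_n}\big(o\leftrightarrow\Lambda_{2.1n}(y)\big)\ge(1-\varepsilon_n)^d\min\big\{c_0,\ \phi^0_{G,t}(o\leftrightarrow\Lambda_{3n}(y))\big\}.$$

*Proof.* Let $h=\lfloor n^{1/(2d)}\rfloor$. Fix $t'\in(t_c,t_0)$, and set $c_0=\frac12\phi^1_{t'}(o\leftrightarrow\infty)$. By (6), some $s\in[t',t_0]$ has $\Delta_s(h,n)\le Cn^{-1/2}$. Hence, for large $n$,
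$$\phi^0_{\Lambda_n,t_0}(o\leftrightarrow\partial\Lambda_h)\ge c_0.\tag{12}$$

Consider a rectangle $P=y+\prod_j[-a_j,a_j]$ with $2n\le a_j\le4n$ for all $j$, and an index $i$ with $a_i\ge3n$. Obtain $W$ from $P$ by increasing every half-width by $2h$. Obtain $P'$ from $W$ by decreasing the $i$-th half-width by $n$. We claim that, for $t\ge t_0$,
$$\phi^0_{G,t+\varepsilon_n}(o\leftrightarrow P')\ge(1-\varepsilon_n)\min\{c_0,\phi^0_{G,t}(o\leftrightarrow P)\}.\tag{13}$$

Apply Proposition 8 with $T=P'$, $\varepsilon=\varepsilon_n$, and the seed $X$ given by Proposition 9 at $t_0$. We bound its three factors.

*First factor.* By Corollary 4, both $k$ and $\log(1/\rho)$ are at most $\kappa^C$. So $\rho^k\ge n^{-o(1)}$, and $e^{-h\rho^k}\le\varepsilon_n/2$.

*Second factor.* If $0$ is at distance more than $h$ from $P$, a path from $o$ to $P$ meets cells at each distance $1,\dots,h$ from $P$. So $\{o\leftrightarrow P\}\subset E_h$. Otherwise $\Lambda_h\subset W$ and $\Lambda_n\subset G$, so $\{o\leftrightarrow\partial\Lambda_h\}\subset E_h$ and (12) applies. In both cases $\phi^0_{G,t}(E_h)$ is at least the minimum in (13).

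*Third factor.* For $x\in W$, choose the facet $F$ normal to $e_i$ whose signs all point from $x$ towards $y$, breaking ties arbitrarily. For $z\in F$,
$$|x_i+z_i-y_i|=\big||x_i-y_i|-n\big|\le a_i+2h-n,$$
and $|x_j+z_j-y_j|\le a_j+2h$ for $j\ne i$. Thus $x+F\subset P'$. Also $\Lambda_{2n^+}(x)\subset G$. So the third factor is at least $1-e^{-c\kappa^2}\ge1-\varepsilon_n/2$.

This proves (13). Apply it for $i=1,\dots,d$ in turn, starting from $P=\Lambda_{3n}(y)$. The final half-widths all equal $2n+2dh\le2.1n$. ∎

**Proposition 11.** *Let $t>t_c$. There is $c>0$ such that the following holds for all large $w$. If $R\subset\mathbb Z^d$ is a rectangle whose sides have between $w$ and $w\log^3w$ sites, then $\phi^0_{R,t}(u\leftrightarrow v)\ge c$ for all vertices $u,v$ of $R$.*

*Proof.* Translate $R$ so that $\Lambda_{\lfloor w/3\rfloor}\subset R$. By FKG, it suffices to treat $u=o$. Let $v\in H_z$ with $z\in R$, and fix $t_0\in(t_c,t)$.

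Set $y_0=z$. Obtain $y_{i+1}$ from $y_i$ by moving every nonzero coordinate one unit towards $0$. Then $y_I=0$ for $I=\|z\|\le w\log^3w$. With $D_i=\min\{i,\lfloor w/3\rfloor\}$, we have $\Lambda_{D_i}(y_i)\subset R$. For large $D_i$, put $n_i=\lfloor D_i/\log^7D_i\rfloor$, so that $3n_i^+\le D_i$.

Let $i_*$ be a large constant, and assume $w\ge3i_*$. Start from $i=I$. As long as $i\ge i_*$, replace $i$ by $i'=i-\lfloor n_i/2\rfloor$. For large $i_*$ we have $n_{i'}\ge0.9n_i$, and so
$$\Lambda_{2.1n_i}(y_i)\subset\Lambda_{3n_{i'}}(y_{i'}).$$
Lemma 10 therefore moves the target from $\Lambda_{3n_i}(y_i)$ to $\Lambda_{3n_{i'}}(y_{i'})$. The cost is an increase $d\varepsilon_{n_i}$ in the parameter and a factor $(1-\varepsilon_{n_i})^d$.

There are $O(j^{10})$ steps with $2^j\le D_i<2^{j+1}$, and each has $\varepsilon_{n_i}=O(j^{-20})$. So we can choose $i_*$, independently of $w$, $R$ and $z$, such that the sum of $d\varepsilon_{n_i}$ over all steps is at most $\min\{t-t_0,\frac12\}$.

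Start the iteration at parameter $t_0$. The first target contains $o$, and the last lies in $\Lambda_{2i_*}(z)$. Hence
$$\phi^0_{R,t}\big(o\leftrightarrow R\cap\Lambda_{2i_*}(z)\big)\ge c_0/2.$$
This is trivially true if $I<i_*$. To finish, open all edges of the bounded connected graph $R\cap\Lambda_{2i_*}(z)$ and use FKG. ∎

## 7. Proofs of the theorems

Fix $t>t_c$ and omit it from the notation. Theorem 1(a) follows from Proposition 11, with finite energy for small $n$. The remaining steps are classical in form; compare [P].

### Proof of Theorem 1(b)

Let $\phi=\phi^\xi_{\Lambda_{6n}}$. Put $w=\lfloor n/\log^2n\rfloor$ and $J=\lfloor n/(w+1)\rfloor$. For large $n$, we have $J\ge\frac12\log^2n$ and $6n+1\le w\log^3w$.

*Existence.* There are $J$ disjoint subgraphs of the form $[0,6n]\times B$, where $B\subset[-n,n]^{d-1}$ is a cube with $w$ sites per side. By Proposition 11, each is crossed lengthwise with probability at least $c$, whatever the configuration outside it. So
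$$\phi(\Lambda_n\not\leftrightarrow\partial\Lambda_{6n})\le(1-c)^J.$$

*Uniqueness.* Let $r_j=2n+j(w+1)$. For $0\le j<J$, define the shell
$$\Sigma_j=\{x:r_j+2\le\|x\|\le r_{j+1}\}.$$
It is a union of $2d$ rectangles to which Proposition 11 applies. Any two of its vertices are linked through a chain of at most three overlapping such rectangles. By FKG, any two vertices of $\Sigma_j$ are connected under $\phi^0_{\Sigma_j}$ with probability at least $c^3$.

Fix vertices $u,v$ of $\Lambda_{2n}$. Let $F_j$ be the event that, in the configuration restricted to $\Lambda_{r_j}$, they lie in distinct clusters that both meet $\partial\Lambda_{r_j}$. Then $F_{j+1}\subset F_j$.

Reveal all edges of $\Lambda_{r_{j+1}}$ that are not in $\Sigma_j$. This determines $F_j$. If $F_{j+1}$ is still possible, then $u$ and $v$ are joined by revealed open paths to two vertices of $\Sigma_j$. Connecting these inside $\Sigma_j$ prevents $F_{j+1}$. Hence $\phi(F_{j+1})\le(1-c^3)\phi(F_j)$.

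Summing over $u,v$ gives
$$\phi(\mathrm{Arm}(2n,4n))\le Cn^{2d}(1-c^3)^J.$$
Both bounds tend to $0$ uniformly in $\xi$. ∎

### Coarse graining

Fix a large $N$. Call a site $x$ *good* if $U_N$ occurs around $Ny$ for every $y$ with $\|y-x\|\le1$, and *bad* otherwise. This depends only on $\Lambda_{7N}(Nx)$. By part (b), given any configuration outside that box, $x$ is bad with probability at most $\delta$, where $\delta\to0$ as $N\to\infty$.

These boxes are disjoint for distinct sites that are congruent modulo $15$. So, in any infinite-volume measure and for any finite set $B$ of sites,
$$\phi(\text{all sites of }B\text{ are bad})\le\delta^{|B|/15^d}.\tag{14}$$

Say that a cluster *crosses at $x$* if it meets both $\Lambda_N(Nx)$ and $\partial\Lambda_{4N}(Nx)$.

**(★)** *If $x$ is good, exactly one cluster crosses at $x$. This cluster also crosses at every $y$ with $\|y-x\|\le1$.*

Indeed, for each such $y$ there is an open path from $\Lambda_N(Ny)$ to $\partial\Lambda_{6N}(Ny)$. It joins $\Lambda_{2N}(Nx)$ to $\partial\Lambda_{4N}(Nx)$, and all paths joining these two sets lie in one cluster.

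### Proof of Theorem 1(c)

Suppose that $C_o$ is finite and not contained in $\Lambda_{10N}$. Let
$$B=\{x:C_o\text{ meets }\Lambda_N(Nx)\}.$$
This is a finite connected set of sites containing $0$, and $C_o$ crosses at every $x\in B$.

Let $\Sigma$ be the set of sites of $B$ adjacent to the infinite component of $\mathbb Z^d\setminus B$. By (★), every site of $\Sigma$ is bad. The set $\Sigma$ is connected for sup-norm adjacency [T], and it has the same diameter as $B$. Thus $|\Sigma|\ge\operatorname{diam}B$ and $\Sigma\subset\Lambda_{|\Sigma|}$. The isoperimetric inequality gives $|\Sigma|\ge c|B|^{(d-1)/d}$.

There are at most $C_d^k$ sup-norm connected subsets of $\Lambda_k$ of size $k$, where $C_d$ depends only on $d$. By (14), if $N$ is large, the probability that the above situation occurs with $|\Sigma|\ge k$ is at most $e^{-k}$.

Finally, $o\leftrightarrow\partial\Lambda_n$ implies $\operatorname{diam}B\ge n/N-1$, and $|B|\ge c|C_o|/N^d$. Both bounds follow. ∎

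### Proof of Theorem 2

The case $p=1$ is trivial. Otherwise, use the cells $H_x=2x+[-1,1]^d$ and put $L=14N+1$. The finitely many $n<L$ are handled by finite energy. For $n\ge L$, the sites $x\in\mathbb Z^r\times\{0\}^{d-r}$ whose subgraph $\Lambda_{7N}(Nx)$ lies in $S_{L,n}$ form an $r$-dimensional cube $K$.

Work under $\phi^0_{S_{L,n}}$. By the domination theorem of [LSS], the good sites of $K$ dominate Bernoulli site percolation with a density tending to $1$ as $N\to\infty$, uniformly in $n$. Since $r\ge2$, the Peierls argument shows that, for large $N$, any two sites $x,y\in K$ are joined by a good path in $K$ with probability at least $1/2$. By (★), one cluster then meets both $\Lambda_N(Nx)$ and $\Lambda_N(Ny)$.

Every vertex of $S_{L,n}$ is within distance $CN$ of such a box. Given $u,v$, choose nearby boxes, and open these boxes together with paths of length at most $CN$ joining them to $u$ and $v$. By FKG and finite energy, $\phi^0_{S_{L,n}}(u\leftrightarrow v)\ge c$ uniformly in $n,u,v$.

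It follows that the infinite slab percolates at $p$, and so does every thicker slab. Conversely, the critical point of a slab is at least $p_c(\mathbb Z^d,q)$ by monotonicity. This proves the convergence of critical points. ∎
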